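\documentclass{amsart}

\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\dist}{\mathsf{dist}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Convergence Actions and Hyperbolicity]{On Convergence Actions and Hyperbolic Structures on Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a group acting as a convergence group on a compact metrizable space $M$ with at least three points. We prove that $G$ acts properly on a locally finite hyperbolic graph whose Gromov boundary is equivariantly homeomorphic to $M$. This answers a question of M.~Kapovich. Such a space was constructed by Bowditch for uniform actions and by Yaman for geometrically finite actions. We give applications to quasi-M\"obius actions, to Floyd boundaries, and to quasiconvexity under changes of peripheral structure.
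\end{abstract}

\maketitle

\section{Introduction}\label{sec.introduction}

Convergence actions were introduced on spheres by Gehring and Martin~\cite{GM87}, and were studied on arbitrary compacta by Tukia and Bowditch~\cite{Tu94, Bo99}. The definition records one feature of a proper action on a proper hyperbolic space: the induced action on the boundary is properly discontinuous on triples of distinct points.

It is natural to ask whether the hyperbolic space can be recovered from this dynamical condition. Bowditch recovered it when the action is cocompact on triples, and so characterized hyperbolic groups~\cite{Bo98}. Yaman recovered it when the action is geometrically finite, and so characterized relatively hyperbolic groups~\cite{Ya04}. Other convergence actions, such as those on Floyd boundaries or on inverse limits of Bowditch boundaries, come with no hyperbolic space attached. In the problem list~\cite{Ka07}, M.~Kapovich asked whether every minimal convergence action on a compact metrizable space is induced by a uniform quasi-action on a hyperbolic space with that boundary. We show that it is, and that one can even obtain a proper isometric action on a proper space.

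\begin{theorem}\label{thm:main}
Let $G$ be a group acting as a convergence group on a compact metrizable space $M$ with at least three points. Then there is a connected, locally finite, hyperbolic graph $X$ with the following properties.
\begin{enumerate}
\item $G$ acts on $X$ by automorphisms, with finite vertex stabilizers.
\item There is a $G$-equivariant homeomorphism $\partial X\to M$.
\end{enumerate}
\end{theorem}

Nothing is assumed about finite generation, torsion, minimality, or the nature of the limit points. The valence of $X$ is unbounded in general. By a result of Dahmani and Yaman~\cite{DY05} this cannot be avoided, already for relatively hyperbolic groups with a peripheral subgroup that is not virtually nilpotent.

\begin{remark}
For general convergence actions, the closest results we know are due to Sun and Azemar. Sun applied Bowditch's construction to a single orbit of annuli, and obtained a hyperbolic space witnessing that non-elementary convergence groups are acylindrically hyperbolic~\cite{Su19}. Azemar related the boundary of that space to a subset of $M$, large enough for the study of random walks~\cite{Az22}. In general the space is not proper and its boundary is not all of $M$.
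\end{remark}

\begin{remark}
The plan of the proof resembles Mart\'inez-Pedroza's comparison of nested peripheral structures~\cite{MP12}. There a structure is enlarged by one hyperbolically embedded subgroup at a time. The new cosets are isolated from the old ones and from each other, and this allows geodesics to be cut and spliced. The constants get worse at each step, which is harmless because there are finitely many steps. We work with annuli instead of cosets; the theorems of~\cite{MP12} are not themselves used. To reach every point of $M$ we need infinitely many enlargements, so no loss in the constants can be afforded. The new ingredient, Proposition~\ref{prop:enlarge}, is that the added annuli can be made \emph{exactly} isolated.

Annulus systems, and the idea of measuring the distance between triples by counting nested annuli, are due to Bowditch~\cite{Bo98}. Chains of well separated walls are used in a similar way by Petyt, Spriano and Zalloum~\cite{PSZ24}.
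\end{remark}

Theorem~\ref{thm:main} and the corollaries below are proved in Section~\ref{sec:proofs}.

\subsection*{Discrete Groups of Isometries}
A convergence action is \emph{non-elementary} if its limit set has at least three points. The same term applies to a proper action on a proper hyperbolic space, through the action on the boundary.

\begin{corollary}\label{cor:class}
A group admits a non-elementary convergence action on a compact metrizable space if and only if it admits a proper non-elementary isometric action on a proper geodesic hyperbolic space.
\end{corollary}

\begin{remark}
For a geometrically finite action, Theorem~\ref{thm:main} supplies the space required by Bowditch's first definition of relative hyperbolicity~\cite{Bo12}. It therefore contains the theorem of Yaman. The proof also gives the theorem of Bowditch, see Remark~\ref{rem:cocompact}.
\end{remark}

\subsection*{Quasi-M\"obius Actions}
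\begin{definition}
The \emph{cross-ratio} of four distinct points of a metric space $(M,d)$ is
\[ [x,y,z,w]=\frac{d(x,z)\,d(y,w)}{d(x,w)\,d(y,z)}.\]
\end{definition}

\begin{corollary}\label{cor:mobius}
Let $G$ and $M$ be as in Theorem~\ref{thm:main}. There are a metric inducing the topology of $M$ and a constant $C\geq 1$ such that
\[ C^{-1}[x,y,z,w]\leq [gx,gy,gz,gw]\leq C\,[x,y,z,w]\]
for all $g\in G$ and all distinct $x,y,z,w\in M$.
\end{corollary}

\subsection*{Floyd Boundaries}
\begin{corollary}\label{cor:floyd}
Let $G$ be a finitely generated group with a Floyd boundary that has at least three points. Then this Floyd boundary is equivariantly homeomorphic to the Gromov boundary of a locally finite hyperbolic graph on which $G$ acts properly.
\end{corollary}

\begin{remark}
Olshanskii, Osin and Sapir asked whether such a group is hyperbolic relative to proper subgroups~\cite[Problem 7.11]{OOS09}. Corollary~\ref{cor:floyd} makes no claim of geometric finiteness. It shows that the other part of relative hyperbolicity, a proper action on a proper hyperbolic space, is always present.
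\end{remark}

\subsection*{One Space for All Peripheral Structures}
\begin{definition}
A \emph{structure} on $G$ is a finite, possibly empty, collection $\mc H$ of infinite proper subgroups such that $G$ is hyperbolic relative to $\mc H$. Its Bowditch boundary is denoted by $\partial(G,\mc H)$. A subgroup is \emph{strongly quasiconvex} in $(G,\mc H)$ if it is relatively quasiconvex and has finite intersection with every conjugate of every member of $\mc H$.
\end{definition}

\begin{corollary}\label{cor:universal}
Let $G$ be a finitely generated group that is not virtually cyclic and admits a structure. Then $G$ acts properly on a locally finite hyperbolic graph $X$ with the following properties.
\begin{enumerate}
\item\label{univ-1} For every structure $\mc H$ there is an equivariant continuous surjection $\partial X\to\partial(G,\mc H)$.
\item\label{univ-2} A subgroup $Q\leq G$ has quasiconvex orbits in $X$ if and only if $Q$ is strongly quasiconvex in $(G,\mc H)$ for some structure $\mc H$.
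\end{enumerate}
\end{corollary}

\begin{remark}
Quasiconvexity with respect to two comparable structures is studied in~\cite{MP12, Ya14, MOY11}. Corollary~\ref{cor:universal} treats all structures at once. If $G$ has a finest structure, its cusped space can serve as $X$. Dunwoody's inaccessible group has no finest structure~\cite{BDM09, MOY11}.
\end{remark}

\subsection*{Outline of the Paper.}

Section~\ref{sec.convergence} collects the facts on convergence actions and hyperbolic spaces that are needed later.

Section~\ref{sec.annuli} introduces isolated annulus systems and shows how to enlarge them. Iterating the enlargement gives Theorem~\ref{thm:system}.

Section~\ref{sec.geometry} uses such a system to put a hyperbolic metric on the space of triples, and compares this metric with the topology of $M$.

Section~\ref{sec:proofs} builds the graph $X$ and deduces the corollaries.

\section{Convergence Actions} \label{sec.convergence}

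Let $(M,\dist)$ be a compact metric space with at least three points, and let $G$ be a group acting on $M$ by homeomorphisms. We write $T\subset M^3$ for the space of ordered triples of distinct points.

\subsection{Definition of Convergence Actions by Gehring and Martin}

\begin{definition}[Convergence Action]
A sequence $(g_n)$ in $G$ \emph{collapses from $r$ to $q$} if it converges to the constant map $q$ uniformly on compact subsets of $M\setminus\{r\}$. The action is a \emph{convergence action} if every sequence of distinct elements of $G$ has a collapsing subsequence.
\end{definition}

\begin{definition}[Limit Points]
The \emph{limit set} $\Lambda(Q)$ of a subgroup $Q\leq G$ consists of the points to which some sequence in $Q$ collapses. A point $r$ is a \emph{conical limit point} of $Q$ if some sequence $(g_n)$ in $Q$ collapses from $r$ to a point $q$, while $g_nr$ converges to a point different from $q$.
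\end{definition}

The limit set is closed and $Q$-invariant. Note that a collapsing sequence takes each value only finitely many times.

\begin{lemma}\label{lem:collapse}
Suppose that $(g_n)$ collapses from $r$ to $q$.
\begin{enumerate}
\item The sequence $(g_n^{-1})$ collapses from $q$ to $r$.
\item The points $r$ and $q$ are determined by $(g_n)$, and neither is isolated.
\item If $\pi\colon M\to N$ is an equivariant continuous surjection onto a compact metrizable $G$-space, then $(g_n)$ collapses on $N$ from $\pi(r)$ to $\pi(q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K\subset M\setminus\{q\}$ be compact and let $W$ be an open neighborhood of $r$. For large $n$ the set $g_n(M\setminus W)$ misses $K$, so $g_n^{-1}K\subset W$. This proves (1).

Since $M$ has at least three points, $q$ is the only possible limit of $g_nx$ shared by all points $x$ but one. If $q$ were isolated, then $g_nx=q=g_ny$ for two distinct points $x,y\neq r$ and large $n$, which is absurd. The statements about $r$ follow from (1).

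For (3), observe that the preimage of a compact subset of $N\setminus\{\pi(r)\}$ is a compact subset of $M\setminus\{r\}$.
\end{proof}

\begin{lemma}\cite{Bo99}\label{lem:proper}
If the action is a convergence action and $K\subset T$ is compact, then $gK\cap K\neq\emptyset$ for only finitely many $g\in G$.
\end{lemma}
\begin{proof}
Otherwise there are a sequence $(g_n)$ collapsing from $r$ to $q$, and triples $a^n$, such that $a^n\to a$ and $g_na^n\to b$ in $T$. Two entries of $a$ differ from $r$. The corresponding entries of $b$ both equal $q$, a contradiction.
\end{proof}

\subsection{Hyperbolic Spaces, the Main Tools}

In a metric space $(Y,d)$, the Gromov product is $\langle b,c\rangle_a=\frac12\left(d(a,b)+d(a,c)-d(b,c)\right)$. The space, which need not be geodesic, is \emph{$\delta$-hyperbolic} if
\[\langle b,c\rangle_a\geq\min\{\langle b,e\rangle_a,\langle e,c\rangle_a\}-\delta\]
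for all $a,b,c,e\in Y$. A sequence $(a^n)$ is a \emph{Gromov sequence} if $\langle a^m,a^n\rangle_o\to\infty$ as $m,n\to\infty$. Two Gromov sequences are \emph{equivalent} if $\langle a^n,b^n\rangle_o\to\infty$, and $\partial Y$ is the set of equivalence classes. If $Y$ is proper and geodesic, then $Y\cup\partial Y$ is compact and metrizable, and a sequence in $Y$ converges to $\xi\in\partial Y$ exactly when it represents $\xi$; see~\cite[Chapter III.H]{BH99}.

\begin{theorem}\cite[Theorem 4.1]{BS00}\label{thm:BS}
Every $\delta$-hyperbolic metric space embeds isometrically in a geodesic $\delta$-hyperbolic metric space.
\end{theorem}

\begin{theorem}\cite[Chapter 5]{GH90}\label{thm:qi}
Let $f\colon X\to Y$ be a quasi-isometric embedding of geodesic spaces, with $Y$ hyperbolic. Then $X$ is hyperbolic, and there is $\lambda\geq1$ such that for all $o,a,b\in X$,
\[\lambda^{-1}\langle a,b\rangle_o-\lambda\leq\langle f(a),f(b)\rangle_{f(o)}\leq\lambda\langle a,b\rangle_o+\lambda .\]
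\end{theorem}

The next result is used only for the corollaries.

\begin{theorem}\cite{Tu94, Bo99, Sw01}\label{thm:conical}
Let $G$ act properly by isometries on a proper geodesic hyperbolic space $X$ with at least three boundary points. Then the action on $\partial X$ is a convergence action. A subgroup $Q$ has quasiconvex orbits if and only if every point of $\Lambda(Q)$ is a conical limit point of $Q$. In that case $Q$ acts cocompactly on the space of pairs of distinct points of $\Lambda(Q)$.
\end{theorem}

\section{Isolated Annulus Systems} \label{sec.annuli}

Let $G$ act as a convergence group on a non-empty compact metric space $(M,\dist)$. In this section and the next, $M$ is assumed to be perfect.

\subsection{Definition of Isolated Systems}

The first definition is Bowditch's~\cite{Bo98}, except that we define the order without taking interiors.

\begin{definition}[Annuli, Chains]
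An \emph{annulus} is an ordered pair $A=(A^-,A^+)$ of disjoint non-empty closed subsets of $M$, called its \emph{sides}, whose \emph{gap} $M\setminus(A^-\cup A^+)$ is non-empty. Its \emph{reverse} is $-A=(A^+,A^-)$, and
\[\size(A)=\min\{\diam A^-,\diam A^+\}.\]
We write $A<B$ if $A^+\cup B^-=M$. A \emph{chain} of length $n$ is a sequence of annuli $A_1<\dots<A_n$.
\end{definition}

If $A<B$, then
\begin{equation}\label{eq:nest}
A^-\subset M\setminus A^+\subset B^- \qquad\text{and}\qquad B^+\subset M\setminus B^-\subset A^+ .
\end{equation}
Hence $<$ is transitive. Since gaps are non-empty, the members of a chain are distinct. Also, $A<B$ if and only if $-B<-A$.

\begin{definition}[Crossing, Isolated Systems]
Two annuli $A$ and $B$ \emph{cross} if each side of $A$ meets each side of $B$. A \emph{system} is a $G$-invariant set of annuli that is closed under reversal. A system is \emph{isolated} if no two of its members cross.
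\end{definition}

Crossing is symmetric, and it is preserved by reversing either annulus, by translating both, and by enlarging sides.

\begin{lemma}\label{lem:finite}
For each annulus $B$ and each $\eta>0$, only finitely many $g\in G$ satisfy $\size(gB)\geq\eta$.
\end{lemma}
\begin{proof}
Otherwise a sequence $(g_n)$ of such elements collapses from some point $r$. One side of $B$ does not contain $r$, and the diameters of its images under $g_n$ tend to zero.
\end{proof}

\subsection{Enlarging an Isolated System}

\begin{lemma}[Shrinking]\label{lem:shrink}
Let $\mc F$ be a finite set of annuli and let $\eta>0$. Let $B$ be an annulus and let $p\in\Int B^+$. Then there is a closed neighborhood $U\subset B^+$ of $p$ such that the annulus $E=(B^-,U)$ has the following properties.
\begin{enumerate}
\item $E$ crosses no translate of a member of $\mc F$.
\item $\size(gE)<\eta$ for every $g\in G$.
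\end{enumerate}
\end{lemma}
\begin{proof}
Let $\kappa=\dist(B^-,B^+)>0$. Whatever $U\subset B^+$ is, an annulus that crosses $E$ has both sides meeting both $B^-$ and $B^+$, so its size is at least $\kappa$. By Lemma~\ref{lem:finite}, only finitely many translates of members of $\mc F$ have size at least $\kappa$. Each of them has a side that does not contain $p$. If $U$ misses these finitely many closed sets, then (1) holds.

Similarly, $\size(gE)\geq\eta$ implies $\size(gB)\geq\eta$, and this inequality holds for only finitely many $g$. If $U$ is small enough, then $\diam gU<\eta$ for each of these elements, and (2) holds.
\end{proof}

Lemma~\ref{lem:shrink} isolates a new annulus from any finite family fixed in advance. We need to add many annuli at once and to isolate them from each other. As in a star refinement, this is done by using two covers of $M$.

\begin{proposition}[Enlargement]\label{prop:enlarge}
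Let $\mc A$ be an isolated system consisting of finitely many orbits, and let $\eta>0$. Then there is an isolated system $\mc A'\supset\mc A$, consisting of finitely many orbits, with the following properties.
\begin{enumerate}
\item\label{enl-1} Every member of $\mc A'\setminus\mc A$ has size less than $\eta$.
\item\label{enl-2} For each $p\in M$ there is $E\in\mc A'$ with $p\in\Int E^+$ and $\diam(M\setminus E^-)\leq\eta$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{The first cover.} Each point of $M$ has an open neighborhood $O\neq M$ of diameter at most $\eta$. Since $M$ is perfect, it also has a closed neighborhood $U_0$ properly contained in $O$. Then $(M\setminus O,U_0)$ is an annulus. By compactness there is a finite set $\mc B$ of annuli of this form such that the sets $\Int B^+$, for $B\in\mc B$, cover $M$. The members of $\mc B$ may cross each other, and they will not be added to $\mc A$.

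\emph{The second cover.} Let $\mc F$ consist of $\mc B$ and of one annulus from each orbit in $\mc A$. For $p\in M$ choose $B_p\in\mc B$ with $p\in\Int B_p^+$. Let $E_p=(B_p^-,U_p)$ be given by Lemma~\ref{lem:shrink} applied to $\mc F$, $\eta$, $B_p$ and $p$. Choose a finite set $S\subset M$ such that the sets $\Int U_p$, for $p\in S$, cover $M$, and put
\[\mc A'=\mc A\cup\{gE_p,\ -gE_p : g\in G,\ p\in S\}.\]
Properties~\eqref{enl-1} and~\eqref{enl-2} hold by construction.

\emph{Isolation.} By the choice of $\mc F$, no $E_p$ crosses a member of $\mc A$. Suppose that $E_p$ crosses $gE_q$, where $p,q\in S$ may be equal and $g\in G$. The sides of $gE_q$ are contained in those of $gB_q$, so $E_p$ crosses $gB_q$. This is impossible because $B_q\in\mc F$. Hence $\mc A'$ is isolated.
\end{proof}

\begin{theorem}\label{thm:system}
There is a system $\mc A$ with the following properties.
\begin{enumerate}
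\item[(S1)] $\mc A$ is isolated.
\item[(S2)] For each $\eta>0$, only finitely many members of $\mc A$ have size at least $\eta$.
\item[(S3)] For each $p\in M$ and each neighborhood $W$ of $p$, there is an infinite chain $A_1<A_2<\cdots$ in $\mc A$ with $M\setminus A_1^-\subset W$ and $p\in\Int A_i^+$ for all $i$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\mc A_0=\emptyset$, and obtain $\mc A_n$ from $\mc A_{n-1}$ by Proposition~\ref{prop:enlarge} with $\eta=1/n$. Put $\mc A=\bigcup_n\mc A_n$. Any two members of $\mc A$ lie in a common $\mc A_n$, which gives (S1).

If $n\geq1/\eta$, then all members of $\mc A$ of size at least $\eta$ lie in $\mc A_n$. This system has finitely many orbits, so Lemma~\ref{lem:finite} gives (S2).

By Proposition~\ref{prop:enlarge}\eqref{enl-2}, for each neighborhood $W$ of $p$ there is $A_1\in\mc A$ with $p\in\Int A_1^+$ and $M\setminus A_1^-\subset W$. Repeating this with $\Int A_1^+$ in place of $W$ gives $A_2$ with $A_1<A_2$. Continuing in this way gives (S3).
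\end{proof}

\section{Chains and the Geometry of Triples} \label{sec.geometry}

Let $G$ and $M$ be as in Section~\ref{sec.annuli}, and let $\mc A$ be a system given by Theorem~\ref{thm:system}. All annuli in this section belong to $\mc A$.

\subsection{Cutting and Splicing Chains}

\begin{convention}
For $a\in T$ and $S\subset M$, we write $a\lhd S$ if at least two entries of $a$ lie in $S$.
\end{convention}

Two elementary facts are used throughout. If $a\lhd S$ and $a\lhd S'$, then $S\cap S'$ contains an entry of $a$. If $S\cup S'=M$, then $a\lhd S$ or $a\lhd S'$.

\begin{definition}[Separation]
Let $F,F'\subset T$ be non-empty. An annulus $A$ \emph{separates $F$ from $F'$} if $a\lhd A^-$ for all $a\in F$ and $b\lhd A^+$ for all $b\in F'$. A chain separates $F$ from $F'$ if each of its members does. The maximal length of such a chain is denoted by $(F|F')$. We omit braces, writing for example $(a|b)$ and $(a|b,c)$.
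\end{definition}

If $A$ separates $a$ from $b$, then each side of $A$ contains two entries of one of these triples. So $\size(A)$ has a positive lower bound depending only on $a$ and $b$, and (S2) shows that $(F|F')$ is finite. This number is symmetric in $F$ and $F'$, it is $G$-invariant, and it vanishes if $F\cap F'\neq\emptyset$.

\begin{lemma}[Cutting]\label{lem:cut}
Let $A_1<\dots<A_n$ be a chain and let $c\in T$. There is $k\in\{0,\dots,n\}$ such that $c\lhd A_i^+$ for $i\leq k$, and $c\lhd A_i^-$ for $i\geq k+2$.
\end{lemma}
\begin{proof}
Let $k$ be the largest index with $c\lhd A_k^+$, and let $k=0$ if there is none. If $k+2\leq n$, then $c\lhd A_{k+2}^-$ because $A_{k+1}^+\cup A_{k+2}^-=M$. Now apply~\eqref{eq:nest}.
\end{proof}

\begin{lemma}[Splicing]\label{lem:splice}
Let $A_1<\dots<A_m$ and $B_1<\dots<B_n$ be chains with $m,n\geq2$. Suppose that the three sets
\[A_m^-\cap B_1^-,\qquad A_m^+\cap B_1^-,\qquad A_m^+\cap B_1^+\]
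are non-empty. Then $A_1<\dots<A_{m-1}<B_2<\dots<B_n$.
\end{lemma}
\begin{proof}
Since $A_m$ and $B_1$ do not cross, $A_m^-\cap B_1^+=\emptyset$. By~\eqref{eq:nest},
\[M\setminus A_{m-1}^+\subset A_m^-\subset M\setminus B_1^+\subset B_2^- . \qedhere\]
\end{proof}

\begin{lemma}\label{lem:tripod}
For all $a,b,c\in T$,
\[(a|b,c)+(a,c|b)-2\ \leq\ (a|b)\ \leq\ (a|b,c)+(a,c|b)+1 .\]
In particular,
\begin{equation}\label{eq:triangle}(a|b)\leq(a|c)+(c|b)+1 .\end{equation}
\end{lemma}
\begin{proof}
For the upper bound, apply Lemma~\ref{lem:cut} to $c$ and a longest chain separating $a$ from $b$.

For the lower bound, let $A_1<\dots<A_m$ separate $a$ from $\{b,c\}$, and let $B_1<\dots<B_n$ separate $\{a,c\}$ from $b$. Each of these annuli separates $a$ from $b$, so we may assume that $m,n\geq2$. The three sets in Lemma~\ref{lem:splice} contain an entry of $a$, of $c$, and of $b$, respectively. Splicing gives a chain of length $m+n-2$ that separates $a$ from $b$.
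\end{proof}

\subsection{Hyperbolicity}

\begin{lemma}\label{lem:ultra}
For all $a,b,c,e\in T$, we have $(a|b,c)\geq\min\{(a|b,e),(a|e,c)\}-1$.
\end{lemma}
\begin{proof}
Let $m$ be the minimum; we may assume that $m\geq2$. Let $A_1<\dots<A_m$ separate $a$ from $\{b,e\}$, and let $B_1<\dots<B_m$ separate $a$ from $\{e,c\}$. If $c\lhd A_{m-1}^+$ or $b\lhd B_{m-1}^+$, then the first $m-1$ members of one of these chains separate $a$ from $\{b,c\}$, as required.

Otherwise $c\lhd A_m^-$ and $b\lhd B_m^-$. Then the sets
\[A_m^-\cap B_m^-,\qquad A_m^+\cap B_m^-,\qquad A_m^-\cap B_m^+,\qquad A_m^+\cap B_m^+\]
contain an entry of $a$, of $b$, of $c$, and of $e$, respectively. This contradicts (S1).
\end{proof}

Define $D(a,b)=(a|b)+1$ for distinct $a,b\in T$, and $D(a,a)=0$.

\begin{proposition}\label{prop:hyperbolic}
The function $D$ is a $G$-invariant $7$-hyperbolic metric on $T$, and its Gromov product satisfies
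\begin{equation}\label{eq:product}\left|\langle b,c\rangle_a-(a|b,c)\right|\leq3 .\end{equation}
\end{proposition}
\begin{proof}
The triangle inequality is~\eqref{eq:triangle}. Put $t_a=(a|b,c)$, $t_b=(b|a,c)$ and $t_c=(c|a,b)$. By Lemma~\ref{lem:tripod}, the numbers $D(a,b)$, $D(a,c)$ and $D(b,c)$ differ by at most $2$ from $t_a+t_b$, $t_a+t_c$ and $t_b+t_c$, respectively. This gives~\eqref{eq:product}. Combining~\eqref{eq:product} with Lemma~\ref{lem:ultra} gives hyperbolicity with constant $3+1+3$.
\end{proof}

The next lemma replaces the existence of geodesics. As in~\cite{Bo98}, an intermediate triple is found by using a point in the gap of an annulus.

\begin{lemma}\label{lem:between}
Let $a,b\in T$, let $n=(a|b)$, and let $k$ be an integer with $3\leq k\leq n-2$. Then there is $c\in T$ with $(a|c)\leq k+2$ and $(c|b)\leq n-k+3$.
\end{lemma}
\begin{proof}
Let $A_1<\dots<A_n$ separate $a$ from $b$, and let $z$ be a point in the gap of $A_k$.

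\emph{Choice of $c$.} Call an entry $u$ of $a$ \emph{bad} if some $B\in\mc A$ has $u,z\in B^+$ and has the other two entries of $a$ in $B^-$. Suppose that two entries $u,u'$ are bad, as witnessed by $B$ and $B'$, and let $u''$ be the third entry. Then
\[z\in B^+\cap B'^+,\quad u\in B^+\cap B'^-,\quad u'\in B^-\cap B'^+,\quad u''\in B^-\cap B'^-,\]
contrary to (S1). So at most one entry of $a$ is bad, and we can choose an entry $x\in A_1^-$ of $a$ that is not bad. In the same way, choose an entry $y\in A_n^+$ of $b$ that is not bad for $b$ and $z$. Since $x\in A_k^-$ and $y\in A_k^+$, the triple $c=(x,y,z)$ belongs to $T$.

\emph{Estimate for $(a|c)$.} Let $B_1<\dots<B_m$ separate $a$ from $c$, with $m\geq2$. We claim that $y\in B_m^+$. If not, then $x,z\in B_m^+$. The two entries of $a$ in $B_m^-$ are then the ones other than $x$, so $x$ is bad, a contradiction.

We splice $B_1<\dots<B_m$ with $A_{k+1}<\dots<A_n$. By~\eqref{eq:nest} we have $x,z\in A_{k+1}^-$, so $c\lhd A_{k+1}^-$. Therefore $B_m^-\cap A_{k+1}^-$ contains an entry of $a$, the set $B_m^+\cap A_{k+1}^-$ contains an entry of $c$, and $B_m^+\cap A_{k+1}^+$ contains $y$. Lemma~\ref{lem:splice} gives the chain
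\[B_1<\dots<B_{m-1}<A_{k+2}<\dots<A_n .\]
It separates $a$ from $b$, because $a\lhd B_1^-$ and $b\lhd A_n^+$. Thus $(m-1)+(n-k-1)\leq n$, that is, $m\leq k+2$.

\emph{Estimate for $(c|b)$.} Apply the same argument to the chain $-A_n<\dots<-A_1$, which separates $b$ from $a$. The annulus $-A_k$ occupies position $n-k+1\leq n-2$ in this chain, so $(b|c)\leq n-k+3$.
\end{proof}

\subsection{Comparison with the Topology}

Topological terms applied to $T$ refer to the topology induced from $M^3$, while the word \emph{bounded} refers to $D$.

\begin{definition}
A sequence $(a^n)$ in $T$ \emph{tends to} $p\in M$ if, for each neighborhood $W$ of $p$, we have $a^n\lhd W$ for all large $n$.
\end{definition}

A sequence tends to at most one point. Since $M^3$ is compact, every sequence in $T$ has a subsequence that either converges in $T$ or tends to a point of $M$.

\begin{lemma}\label{lem:infinity}
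Let $o\in T$, and suppose that $(a^n)$ tends to $p$ and $(b^n)$ tends to $q$. If $p=q$, then $(o|a^n,b^n)\to\infty$. If $p\neq q$, then $(o|a^n,b^n)$ is bounded.
\end{lemma}
\begin{proof}
Suppose that $p=q$. Let $W$ be a neighborhood of $p$ that contains at most one entry of $o$, and take a chain as in (S3). Then $o\lhd A_1^-$. For each $N$, the chain $A_1<\dots<A_N$ separates $o$ from $\{a^n,b^n\}$ once $n$ is large.

Suppose that $p\neq q$, and choose neighborhoods $W$ of $p$ and $W'$ of $q$ at positive distance from each other. For large $n$, an annulus $A$ that separates $o$ from $\{a^n,b^n\}$ has $A^+$ meeting both $W$ and $W'$, while $A^-$ contains two entries of $o$. So $\size(A)$ has a positive lower bound independent of $n$, and (S2) applies.
\end{proof}

\begin{lemma}\label{lem:local}
Each $a\in T$ has a neighborhood $N$ such that $(b|c)=0$ for all $b,c\in N$.
\end{lemma}
\begin{proof}
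Choose $\eta>0$ and a neighborhood $N_0$ of $a$ such that the entries of every triple in $N_0$ are pairwise at distance at least $\eta$. An annulus separating two triples of $N_0$ has size at least $\eta$. By (S2) there is $\kappa>0$ such that $\dist(A^-,A^+)\geq\kappa$ for all annuli $A$ of size at least $\eta$.

If $A$ separates $b=(b_1,b_2,b_3)$ from $c=(c_1,c_2,c_3)$, then $b_i\in A^-$ and $c_i\in A^+$ for some common index $i$. It therefore suffices to take $N\subset N_0$ so small that $\dist(b_i,c_i)<\kappa$ for all $b,c\in N$ and all $i$.
\end{proof}

\begin{corollary}\label{cor:bounded}
A subset of $T$ is bounded if and only if it is relatively compact.
\end{corollary}
\begin{proof}
A relatively compact set is covered by finitely many neighborhoods as in Lemma~\ref{lem:local}, so it is bounded. A set that is not relatively compact contains a sequence $(a^n)$ tending to a point of $M$. By Lemma~\ref{lem:infinity}, $(o|a^n)\to\infty$.
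\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main} for Perfect Spaces}

Assume that $M$ is perfect, and keep the notation of Section~\ref{sec.geometry}. By Zorn's lemma there is a maximal $G$-invariant subset $V\subset T$ such that $(a|b)\geq1$ whenever $a,b\in V$ lie in different orbits.

\begin{lemma}\label{lem:net}
For each $c\in T$ there is $v\in V$ with $(c|v)=0$. Moreover, bounded subsets of $V$ are finite.
\end{lemma}
\begin{proof}
If $c\in V$, take $v=c$. Otherwise maximality gives $g\in G$ and $w\in V$ with $(gc|w)=0$, and we take $v=g^{-1}w$.

A bounded subset of $V$ is relatively compact by Corollary~\ref{cor:bounded}, so it is covered by finitely many neighborhoods as in Lemma~\ref{lem:local}. Each of these meets at most one orbit in $V$. Each orbit meets a compact subset of $T$ in a finite set, by Lemma~\ref{lem:proper}.
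\end{proof}

Let $X$ be the graph with vertex set $V$ in which distinct vertices $a,b$ are adjacent when $(a|b)\leq8$. It is locally finite by Lemma~\ref{lem:net}. The group $G$ acts on $X$ by automorphisms, and vertex stabilizers are finite by Lemma~\ref{lem:proper}.

\begin{proposition}\label{prop:graph}
The graph $X$ is connected and hyperbolic. Given $o\in V$ and sequences $(a^n)$, $(b^n)$ in $V$, the Gromov product of $a^n$ and $b^n$ in $X$, based at $o$, tends to infinity if and only if $(o|a^n,b^n)$ does.
\end{proposition}
\begin{proof}
Let $d_X$ be the path metric. Adjacent vertices are at $D$-distance at most $9$, so $D\leq9\,d_X$ on $V$.

We prove that $d_X(a,b)\leq(a|b)+1$ by induction on $n=(a|b)$. This is clear if $n\leq8$. If $n\geq9$, then Lemma~\ref{lem:between} with $k=5$ gives $c\in T$ with $(a|c)\leq7$ and $(c|b)\leq n-2$. Choose $v\in V$ with $(c|v)=0$. By~\eqref{eq:triangle}, $(a|v)\leq8$ and $(v|b)\leq n-1$. Hence
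\[d_X(a,b)\leq1+d_X(v,b)\leq n+1 .\]

Thus $X$ is connected, and $(V,d_X)$ is bi-Lipschitz equivalent to $(V,D)$. By Proposition~\ref{prop:hyperbolic} and Theorem~\ref{thm:BS}, the space $(T,D)$ embeds isometrically in a geodesic hyperbolic space. So $X$ embeds quasi-isometrically in that space. Both conclusions now follow from Theorem~\ref{thm:qi} and~\eqref{eq:product}.
\end{proof}

\begin{proposition}\label{prop:boundary}
There is a $G$-equivariant homeomorphism $\phi\colon\partial X\to M$.
\end{proposition}
\begin{proof}
\emph{Definition of $\phi$.} Let $(a^n)$ be a Gromov sequence of vertices of $X$. It leaves every bounded set, so by Corollary~\ref{cor:bounded} no subsequence converges in $T$. Hence every subsequence has a further subsequence that tends to a point of $M$. By Lemma~\ref{lem:infinity} and Proposition~\ref{prop:graph}, all points obtained in this way coincide. Therefore $(a^n)$ tends to a point of $M$.

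The same two results show that a sequence of vertices tending to a point of $M$ is a Gromov sequence, and that two such sequences are equivalent exactly when they tend to the same point. This defines an equivariant injection $\phi\colon\partial X\to M$.

\emph{Surjectivity.} Let $p\in M$. Since $M$ is perfect, there are triples $c^n$ all of whose entries converge to $p$. Choose $v^n\in V$ with $(v^n|c^n)=0$. Given a neighborhood $W$ of $p$, take a chain as in (S3). For large $n$ we have $c^n\lhd A_2^+$. As $A_2$ does not separate $v^n$ from $c^n$, the relation $v^n\lhd A_2^-$ fails, and so $v^n\lhd A_1^+$. Since $A_1^+\subset M\setminus A_1^-\subset W$, the sequence $(v^n)$ tends to $p$.

\emph{Continuity.} Let $\xi_n\to\xi$ in $\partial X$, and suppose that $\phi(\xi_n)$ converges to a point $q$. Fix a metric on the compact space $X\cup\partial X$. Choose a vertex $a^n$ within distance $1/n$ of $\xi_n$, such that two entries of $a^n$ lie within distance $1/n$ of $\phi(\xi_n)$ in $M$. Then $(a^n)$ represents $\xi$ and tends to $q$, so $q=\phi(\xi)$. As $M$ is compact, this proves that $\phi$ is continuous. A continuous bijection between compact metrizable spaces is a homeomorphism.
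\end{proof}

Propositions~\ref{prop:graph} and~\ref{prop:boundary} prove Theorem~\ref{thm:main} when $M$ is perfect. This covers every minimal non-elementary action, and so answers the question of Kapovich.

\begin{remark}\label{rem:cocompact}
If $G$ acts cocompactly on $T$, then $V$ consists of finitely many orbits by Corollary~\ref{cor:bounded} and Lemma~\ref{lem:net}. So $G$ acts geometrically on $X$ and is a hyperbolic group with boundary $M$. This is the main theorem of~\cite{Bo98}.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:main} in General}

We replace each isolated point by an arc. List the isolated points of $M$ as $p_1,p_2,\dots$, a finite or infinite sequence. Put $h(p_k)=1/k$, and put $h=0$ at all other points. The function $h$ is upper semicontinuous, so
\[M'=\{(p,t)\in M\times[0,1] : t\leq h(p)\}\]
is compact. It is also perfect. Let $G$ act on $M'$ by
\[g\,(p,\,s\,h(p))=(gp,\,s\,h(gp)),\qquad 0\leq s\leq1 .\]
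Each $g$ is continuous on the arcs over isolated points, and these arcs are open in $M'$. It is continuous at the remaining points because $h$ is continuous, with value $0$, at every non-isolated point of $M$.

Suppose that $(g_n)$ collapses on $M$ from $r$ to $q$. By Lemma~\ref{lem:collapse}, neither point is isolated. So a compact subset of $M'\setminus\{(r,0)\}$ projects to a compact subset of $M\setminus\{r\}$, and the preimages of the neighborhoods of $q$ form a neighborhood basis at $(q,0)$. Hence $(g_n)$ collapses on $M'$ from $(r,0)$ to $(q,0)$, and the action on $M'$ is a convergence action.

Let $X'$ be the graph constructed above for $M'$. Then $M=M\times\{0\}$ is a closed invariant subset of $\partial X'$. Let $Y$ be the union of all bi-infinite geodesics of $X'$ with both endpoints in $M$. This set is invariant, and by thinness of ideal polygons it is $R$-quasiconvex for some integer $R$. Since $M$ is closed, the set of accumulation points of $Y$ in $\partial X'$ is exactly $M$.

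Let $X$ be the subgraph spanned by the vertices within distance $R$ of $Y$. Any two of its vertices are joined in $X$ by a path that goes to $Y$, follows a geodesic of $X'$, and returns. Thus $X$ is connected and $d_{X'}\leq d_X\leq d_{X'}+4R$. It follows that $X$ is hyperbolic, and that its inclusion in $X'$ identifies $\partial X$ equivariantly with $M$. \qed

\subsection{Proof of Corollary~\ref{cor:class}}

One implication is Theorem~\ref{thm:main}. The other is the first assertion of Theorem~\ref{thm:conical}. \qed

\subsection{Proof of Corollary~\ref{cor:mobius}}

Identify $M$ with $\partial X$. By~\cite[Proposition III.H.3.21]{BH99}, for small $\varepsilon>0$ there is a metric inducing the topology of $\partial X$ that agrees with $e^{-\varepsilon\langle x,y\rangle_o}$ up to a bounded factor. The expression
\[\langle x,z\rangle_o+\langle y,w\rangle_o-\langle x,w\rangle_o-\langle y,z\rangle_o\]
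does not depend on $o$ when $x,y,z,w\in X$. For distinct boundary points, changing $o$ therefore alters it by an amount bounded in terms of the hyperbolicity constant. Applying $g$ to the four points has the same effect as replacing $o$ by $g^{-1}o$, and the conclusion follows. \qed

\subsection{Proof of Corollary~\ref{cor:floyd}}

A Floyd boundary of a finitely generated group is compact and metrizable, and Karlsson proved that the group acts on it as a convergence group~\cite{Kar03}. Apply Theorem~\ref{thm:main}. \qed

\subsection{Proof of Corollary~\ref{cor:universal}}

A structure $\mc H$ \emph{refines} a structure $\mc K$ if each member of $\mc H$ is conjugate into a member of $\mc K$. We use the following known results.

\begin{theorem}\label{thm:structures}
Let $G$ be finitely generated and not virtually cyclic.
\begin{enumerate}
\item\label{str-1} \cite[Sections 6 and 7]{MOY11} There are countably many structures on $G$, and any two have a common refinement.
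\item\label{str-2} \cite{MOY12, Ya14} If $\mc H$ refines $\mc K$, then there is an equivariant continuous surjection $\partial(G,\mc H)\to\partial(G,\mc K)$.
\item\label{str-3} \cite{Bo12, Hr10} For each structure $\mc H$, the space $\partial(G,\mc H)$ is infinite, compact and metrizable, and $G$ acts on it as a convergence group. A subgroup $Q$ is relatively quasiconvex if and only if each point of its limit set is a conical limit point or a bounded parabolic point for $Q$.
\end{enumerate}
\end{theorem}

A parabolic point is never conical~\cite{Tu98}. So by~\eqref{str-3}, a subgroup $Q$ is strongly quasiconvex in $(G,\mc H)$ exactly when every point of its limit set in $\partial(G,\mc H)$ is a conical limit point of $Q$.

\begin{proof}[Proof of Corollary~\ref{cor:universal}]
By Theorem~\ref{thm:structures}\eqref{str-1}, there are structures $\mc H_1,\mc H_2,\dots$, each refining the previous one, such that every structure is refined by some $\mc H_i$. Let $M_i=\partial(G,\mc H_i)$. Let $M$ be the inverse limit of these spaces under the maps of Theorem~\ref{thm:structures}\eqref{str-2}, with its surjections $\pi_i\colon M\to M_i$. It is infinite, compact and metrizable.

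\emph{The action on $M$ is a convergence action.} By a diagonal argument, any sequence of distinct elements has a subsequence $(g_n)$ that collapses on every $M_i$, say from $r_i$ to $q_i$. By Lemma~\ref{lem:collapse}, the sequences $(r_i)$ and $(q_i)$ define points $r,q\in M$. If $K\subset M\setminus\{r\}$ is compact, then $r_i\notin\pi_i(K)$ for all large $i$. For these $i$, the maps $\pi_i\circ g_n$ converge to $q_i$ uniformly on $K$. Hence $(g_n)$ collapses from $r$ to $q$.

Let $X$ be given by Theorem~\ref{thm:main}, and identify $\partial X$ with $M$. Statement~\eqref{univ-1} follows from Theorem~\ref{thm:structures}\eqref{str-2}. We prove~\eqref{univ-2}, writing $\Lambda$ for the limit set of $Q$ in $M$.

\emph{From a structure to $X$.} Suppose that $Q$ is strongly quasiconvex in $(G,\mc H)$, and let $\pi\colon M\to\partial(G,\mc H)$ be as in~\eqref{univ-1}. Let $x\in\Lambda$. Then $\pi(x)$ is a limit point of $Q$, so it is conical. Choose a sequence $(g_n)$ in $Q$ that collapses from $\pi(x)$ to $z$, with $g_n\pi(x)\to y\neq z$. After passing to a subsequence, $(g_n)$ collapses on $M$ from some $r$ to some $q$, and $g_nx$ converges to some $y'$. Now $\pi(q)=z$ and $\pi(y')=y$, so $y'\neq q$. This forces $x=r$, and so $x$ is a conical limit point of $Q$. By Theorem~\ref{thm:conical}, the orbits of $Q$ in $X$ are quasiconvex.

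\emph{From $X$ to a structure.} Suppose that $Q$ has quasiconvex orbits in $X$. By Theorem~\ref{thm:conical}, there is a compact set $K$ of pairs of distinct points of $\Lambda$ whose $Q$-translates cover all such pairs. The closed sets
\[\{(x,y)\in K : \pi_i(x)=\pi_i(y)\}\]
decrease and have empty intersection, so one of them is empty. For the corresponding $i$, equivariance shows that $\pi_i$ is injective on $\Lambda$.

By Lemma~\ref{lem:collapse}, every limit point of $Q$ in $M_i$ has the form $\pi_i(x)$ with $x\in\Lambda$. By Theorem~\ref{thm:conical}, some sequence $(g_n)$ in $Q$ collapses from $x$ to a point $q$, with $g_nx\to y\neq q$. Both $y$ and $q$ lie in $\Lambda$, so $\pi_i(y)\neq\pi_i(q)$. Thus $\pi_i(x)$ is a conical limit point of $Q$. It follows that $Q$ is strongly quasiconvex in $(G,\mc H_i)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Az22} A.~Azemar, \emph{Random walks on convergence groups}, Groups Geom. Dyn. 16 (2022).

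\bibitem{BDM09} J.~Behrstock, C.~Dru\c{t}u and L.~Mosher, \emph{Thick metric spaces, relative hyperbolicity, and quasi-isometric rigidity}, Math. Ann. 344 (2009).

\bibitem{BS00} M.~Bonk and O.~Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000).

\bibitem{Bo98} B.~H.~Bowditch, \emph{A topological characterisation of hyperbolic groups}, J. Amer. Math. Soc. 11 (1998).

\bibitem{Bo99} B.~H.~Bowditch, \emph{Convergence groups and configuration spaces}, in Geometric Group Theory Down Under, de Gruyter, 1999.

\bibitem{Bo12} B.~H.~Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).

\bibitem{BH99} M.~R.~Bridson and A.~Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem{DY05} F.~Dahmani and A.~Yaman, \emph{Bounded geometry in relatively hyperbolic groups}, New York J. Math. 11 (2005).

\bibitem{GM87} F.~W.~Gehring and G.~J.~Martin, \emph{Discrete quasiconformal groups I}, Proc. London Math. Soc. 55 (1987).

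\bibitem{GH90} \'E.~Ghys and P.~de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.

\bibitem{Hr10} G.~C.~Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010).

\bibitem{Ka07} M.~Kapovich, \emph{Problems on boundaries of groups and Kleinian groups}, problem list, 2007.

\bibitem{Kar03} A.~Karlsson, \emph{Free subgroups of groups with nontrivial Floyd boundary}, Comm. Algebra 31 (2003).

\bibitem{MP12} E.~Mart\'inez-Pedroza, \emph{On quasiconvexity and relatively hyperbolic structures on groups}, Geom. Dedicata 157 (2012); arXiv:0811.2384.

\bibitem{MOY11} Y.~Matsuda, S.~Oguni and S.~Yamagata, \emph{The universal relatively hyperbolic structure on a group and relative quasiconvexity for subgroups}, arXiv:1106.5288.

\bibitem{MOY12} Y.~Matsuda, S.~Oguni and S.~Yamagata, \emph{Blowing up and down compacta with geometrically finite convergence actions of a group}, preprint, 2012.

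\bibitem{OOS09} A.~Yu.~Olshanskii, D.~V.~Osin and M.~V.~Sapir, \emph{Lacunary hyperbolic groups}, Geom. Topol. 13 (2009).

\bibitem{PSZ24} H.~Petyt, D.~Spriano and A.~Zalloum, \emph{Hyperbolic models for CAT(0) spaces}, Adv. Math. 450 (2024).

\bibitem{Su19} B.~Sun, \emph{A dynamical characterization of acylindrically hyperbolic groups}, Algebr. Geom. Topol. 19 (2019).

\bibitem{Sw01} E.~L.~Swenson, \emph{Quasi-convex groups of isometries of negatively curved spaces}, Topology Appl. 110 (2001).

\bibitem{Tu94} P.~Tukia, \emph{Convergence groups and Gromov's metric hyperbolic spaces}, New Zealand J. Math. 23 (1994).

\bibitem{Tu98} P.~Tukia, \emph{Conical limit points and uniform convergence groups}, J. Reine Angew. Math. 501 (1998).

\bibitem{Ya04} A.~Yaman, \emph{A topological characterisation of relatively hyperbolic groups}, J. Reine Angew. Math. 566 (2004).

\bibitem{Ya14} W.~Yang, \emph{Peripheral structures of relatively hyperbolic groups}, J. Reine Angew. Math. 689 (2014).

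\end{thebibliography}

\end{document}
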